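# Unbounded non-cancellation for closed 4-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $k\ge1$ we construct infinitely many closed smooth 4-manifolds that become diffeomorphic after connected sum with $k$ copies of $S^2\times S^2$, but are pairwise not homotopy equivalent after connected sum with $k-1$ copies. We also show that, for a single finitely presented fundamental group, cancellation of $S^2\times S^2$ fails at every level. The same holds in all higher even dimensions and for finite 2-complexes.

## 1. Introduction

Manifolds are connected. We write $W=S^n\times S^n$, and $rW$ for the connected sum of $r$ copies of $W$. The main case is $n=2$.

### The problem

Stable classification determines a manifold up to connected sum with copies of $W$. The cancellation problem asks how many of these copies can be removed. It has two basic forms.

* **One stabilisation.** If $M\# rW\cong M'\# rW$ for some $r$, does $r=1$ suffice? Does any universal $r$ suffice?
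* **Cancellation at level $\ell$.** Say that $M$ has level at least $\ell$ if $M\# rW\cong X\#(r+\ell)W$ for some $X$ and $r$. Does $M\#W\cong M'\#W$ imply $M\cong M'$ for all such $M$ with a given fundamental group?

Nicholson [Ni, §1.4] records that, for each $\ell\ge1$, it is open whether cancellation at level $\ell$ fails for closed smooth 4-manifolds over any group, either up to homeomorphism or up to diffeomorphism. He attributes the smooth question to Kreck and to Crowley.

### Previous results

For closed oriented 4-manifolds with finite fundamental group, Hambleton and Kreck [HK] proved that, up to homeomorphism, one stabilisation suffices and cancellation holds at level one. There are cancellation bounds for polycyclic-by-finite groups (Crowley–Sixt [CS]) and for virtually abelian groups (Khan [Kh]). Friedrich [Fr] treats group rings of finite unitary stable rank.

In the other direction, Kreck and Schafer [KS] found pairs of closed smooth 4-manifolds that are stably diffeomorphic but not homotopy equivalent. Hambleton and Nicholson [HN] found arbitrarily large finite families, using their quadratic bias invariant. All of these have finite fundamental group, so they become homeomorphic after one stabilisation. Hofmann and Nicholson [HoN] recently found an infinite family, whose members become diffeomorphic after one stabilisation.

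For 2-complexes, Nicholson [Ni, Theorem B] proved that cancellation fails at level $\ell$ over a group depending on $\ell$. His examples become homotopy equivalent after adding one 2-sphere.

To my knowledge, no pair of stably homeomorphic closed 4-manifolds was known to need more than one stabilisation.

### Results

Put $\kappa=1$ for $n$ even and $\kappa=\sqrt{-1}$ for $n$ odd. For a closed oriented $2n$-manifold $V$, the intersection form on $H_n(V;\mathbb C)$ multiplied by $\kappa$ is hermitian. Let $b^\pm(V)$ be its numbers of positive and negative eigenvalues. For example, $b^\pm(rW)=r$.

**Theorem A.** *Let $n\ge2$ and $k\ge1$. There are a finitely presented torsion-free group $G$, infinite sets $I_j$ for $j\ge0$, and closed smooth stably parallelisable $2n$-manifolds $M$ and $M_{j,i}$ $(j\ge0,\ i\in I_j)$ with fundamental group $G$, such that:*

1. *$M_{j,i}\#kW$ is diffeomorphic to $M\#(j+k)W$.*
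2. *The manifolds $M_{j,i}\#rW$, for $j\ge0$, $i\in I_j$ and $0\le r<k$, are pairwise not homotopy equivalent.*
3. *If $0\le r<k$, then $M_{j,i}\#rW$ is not homotopy equivalent to $X\#(r+1)W$ for any closed topological manifold $X$.*
4. *Let $V$ be a closed oriented simply connected topological $2n$-manifold with $\min(b^+(V),b^-(V))<k$. For each $j$, the manifolds $M_{j,i}\#V$, $i\in I_j$, are pairwise not homotopy equivalent.*

Homotopy equivalences need not preserve orientations or identifications of fundamental groups. Both forms of the cancellation problem therefore have negative answers.

**Corollary.**

*(a) For every $k\ge1$ there is an infinite family of closed smooth 4-manifolds, any two of which need exactly $k$ stabilisations to become diffeomorphic, homeomorphic or homotopy equivalent.*

*(b) There is a finitely presented group over which cancellation for closed smooth 4-manifolds fails at every level, for each of these three relations.*

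For (a), fix $j$ and use (1) and (2). For (b), take $k=1$ and $j\ge1$. Then $M_{j,i}$ and $M\#jW$ have level at least $j$ and become diffeomorphic after one stabilisation. By (3), $M_{j,i}$ does not split off even one copy of $W$ up to homotopy.

**Theorem B.** *For $n=2$ and the same $G$ and $I_j$, there are finite 2-complexes $Y$ and $Y_{j,i}$ with fundamental group $G$ such that*
$$Y_{j,i}\vee kS^2\simeq Y\vee(j+k)S^2,$$
*while the complexes $Y_{j,i}\vee rS^2$, for $j\ge0$, $i\in I_j$ and $0\le r<k$, are pairwise not homotopy equivalent.*

Two related questions are not settled here. The group $G$ depends on $k$, so we do not decide whether the number of stabilisations is bounded in terms of the fundamental group, as asked in [Ha]. Also, our examples say nothing about stabilising homeomorphic simply connected smooth 4-manifolds.

### Method

We follow the strategy of [HN], which builds on [Me] and [KS]. There one replaces a relator $[x,y]$ by $[x^r,y]$, which changes the generator of a cyclic subgroup commuting with $y$. The bias measures the effect on the Hopf map $H_2(Y)\to H_2(\pi_1Y)$. The quadratic bias is the part of it that survives in the boundary of a thickening of $Y$. Both invariants vanish after one stabilisation.

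We replace the cyclic subgroup by a group with many generating tuples, and the unit $r\in\mathbb Z/m$ by a rectangular matrix. As coefficients we use a Hilbert module $E$ such that $E^k$ absorbs direct summands but $E^{k-1}$ does not. Proposition 5.2, our analogue of the formula expressing the quadratic bias through the bias, shows that the resulting invariant survives doubling without loss.

The module $E$ comes from the Euler class method of Villadsen [Vi] and Rørdam [Rø]. Commutator relators for different generating sets were used by Lustig [Lu], and stabilisation of generating tuples was studied by Evans [Ev].

Fix $n\ge2$ and $k\ge1$ from now on.

## 2. The coefficient module

Let $\Omega=\prod_{m\ge1}\mathbb{CP}^{k-1}$, a compact metrisable space, and let $A=C(\Omega,\mathbb C)$. We use Hilbert $A$-modules [La], with inner products conjugate-linear in the first variable. Such a module $E$ has a Hilbert space fibre $E_\omega$ at each $\omega\in\Omega$, and adjointable operators act on the fibres.

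Call elements $e_1,\dots,e_d$ *independent* if they are linearly independent in every fibre. Equivalently, their Gram matrix is positive definite at every point of $\Omega$. For an $A$-submodule $P$ of a Hilbert module, not necessarily closed, put
$$\mu(P)=\sup\{d: P\text{ contains }d\text{ independent elements}\}\in\{0,1,\dots,\infty\}.$$

Let $\xi_m$ be the pullback to $\Omega$ of the hermitian line bundle $\mathcal O(1)$ on the $m$-th factor. Let $E_m$ be its module of continuous sections, and let
$$E=\bigoplus_{m\ge1}E_m$$
be the Hilbert module direct sum.

**Lemma 2.1.**

*(a) $E^k$ and $E^{k+1}$ are unitarily isomorphic to $\ell^2(A)$. In particular $\mu(E^k)=\infty$.*

*(b) If $i\ge0$ and $0\le r<k$, then $\mu(A^i\oplus E^r)=i$.*

*Proof.* (a) The homogeneous coordinates give a nowhere zero section of $\xi_m^{\oplus k}$, so $A$ is an orthogonal summand of $E_m^k$. Hence $E^k$ and $E^{k+1}$ both have the form $\ell^2(A)\oplus P$ with $P$ countably generated. By Kasparov's stabilisation theorem [La, Theorem 6.2], every such module is unitarily isomorphic to $\ell^2(A)$.

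(b) Clearly $\mu\ge i$. Suppose there are $i+1$ independent elements. Since $\Omega$ is compact, independence is preserved by small perturbations in norm. We may therefore assume that the elements involve only $E_1,\dots,E_m$, for some $m\ge1$. Restrict them to a slice $(\mathbb{CP}^{k-1})^m\times\{\mathrm{pt}\}$. They give $i+1$ everywhere independent sections of
$$\xi=\mathbb C^i\oplus(\xi_1\oplus\dots\oplus\xi_m)^{\oplus r},$$
a bundle of rank $i+rm$. This is impossible if $r=0$. If $r>0$, it forces $c_{rm}(\xi)=0$. But
$$c_{rm}(\xi)=c_1(\xi_1)^r\cdots c_1(\xi_m)^r\ne0,$$
because $r\le k-1$. ∎

By (a) there is a unitary $D:E^{k+1}\to E^k$. The backward shift on $\ell^2(A)$ gives an operator $S:E^k\to E^k$ with $SS^*=1$ and with $\ker S^i$ unitarily isomorphic to $A^i$. We regard $D$ and $S$ as matrices over the unital C\*-algebra of adjointable operators on $E$.

Every element of a unital C\*-algebra is a finite sum of unitaries. Indeed, a self-adjoint $a$ with $\|a\|\le2$ equals $u+u^*$, where $u=a/2+\sqrt{-1}\,(1-a^2/4)^{1/2}$. The general case follows by taking integer multiples and real and imaginary parts.

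We can therefore choose a free group $F$ on a finite set $T$ with $|T|\ge2$, a unitary representation
$$\rho:F\to U(E),$$
and matrices $d,d',s,s'$ over $\mathbb ZF$ that $\rho$ sends to $D,D^*,S,S^*$. Let $R$ be the quotient of $\mathbb ZF$ by the two-sided ideal generated by the entries of $dd'-1_k$ and $ss'-1_k$. The action of $\mathbb ZF$ on $E$ factors through $R$.

For $i,j\ge0$ define a $k\times(k+j)$ matrix over $R$ by
$$J_{j,i}=s^i\,d\,(d\oplus1_1)\cdots(d\oplus1_{j-1}).$$
In particular $J_{0,i}=s^i$ and $J_{0,0}=1_k$. Each factor has a right inverse over $R$, and $\rho(J_{j,i})$ is a unitary followed by $S^i$. Hence:

**(2.2)** *The columns of $J_{j,i}$ generate the right $R$-module $R^k$. The kernel of $\rho(J_{j,i}):E^{k+j}\to E^k$ is unitarily isomorphic to $A^i$.*

## 3. The groups

Let
$$\Delta=(R^k\oplus R^2)\rtimes F,\qquad (v,f)(v',f')=(vf'+v',ff').$$
Let $\bar x,\bar y\in\Delta$ be the standard basis vectors of $R^2$. They commute. By (2.2), for every $(j,i)$ the group $\Delta$ is generated by $T$, the columns of $J_{j,i}$, and $\bar x,\bar y$.

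The group $\Delta$ is recursively presented. Take $T$ and the $k+2$ basis vectors as generators. The relations say that all $F$-conjugates of the basis vectors commute, and that each basis vector is annihilated by $fcf'$, where $f,f'\in F$ and $c$ is one of the finitely many defining relators of $R$.

By Higman's embedding theorem [Hi], $\Delta$ embeds in a finitely presented group $\Gamma_0$. Put $\Gamma=\Gamma_0\times F$. Embed $\Delta$ in $\Gamma$ using this embedding and the projection $\Delta\to F$. Then $\Delta\to F$ extends to $\Gamma$. Also $\Delta$ has infinite index in $\Gamma$, since it meets $1\times F$ trivially.

We need a variant of the Rips construction [Ri].

**Lemma 3.1.** *There are a torsion-free hyperbolic group $L$ with a finite aspherical presentation complex $K$, a surjection $L\to\Gamma$, and lifts $x,y\in L$ of $\bar x,\bar y$, such that the kernel $Q$ is finitely generated, non-abelian and contained in $\langle x,y\rangle$.*

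*Proof.* Choose a finite presentation of $\Gamma$ with non-empty reduced relators, whose generating set $\mathcal X$ contains letters $x,y$ representing $\bar x,\bar y$. Take two new letters $p,q$. Let $w_1,\dots,w_c$ list the relators of $\Gamma$ together with the words
$$g^{\epsilon}pg^{-\epsilon},\quad g^{\epsilon}qg^{-\epsilon}\qquad(g\in\mathcal X,\ \epsilon=\pm1).$$
For a large integer $a$ put
$$u_\ell=\prod_{m=\ell a+1}^{\ell a+a}pq^m,\qquad v_\ell=\prod_{m=\ell a+1}^{\ell a+a}xy^mx^{-1}y^{-m},$$
and define
$$L=\langle \mathcal X,p,q\mid w_1u_1,\dots,w_cu_c,\ pv_1,\ qv_2\rangle.$$

The relators are cyclically reduced and have length at least $a^2$. Call the words $pq^mp$ and $xy^mx^{-1}$, for $m>a$, *markers*. Once $a$ exceeds the lengths of the $w_\ell$, each marker occurs at most once in all the cyclic relators and their inverses together. There is a constant $C$, independent of $a$, such that every subword of length at least $Ca$ of these cyclic words contains a marker or the inverse of one. So pieces have length less than $Ca$, and no relator is a proper power.

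For large $a$ the presentation therefore satisfies $C'(1/6)$. By small cancellation theory [LS, BH], its complex is aspherical and $L$ is torsion-free and hyperbolic. Also $[p,q]\ne1$, since a non-empty reduced word representing $1$ contains more than half of a relator.

The conjugation relators show that $Q=\langle p,q\rangle$ is normal. The quotient $L/Q$ is $\Gamma$ with the extra relations $v_1=v_2=1$. These already hold in $\Gamma$, because $\bar x$ and $\bar y$ commute. Finally, $p=v_1^{-1}$ and $q=v_2^{-1}$ lie in $\langle x,y\rangle$. ∎

Centralisers of non-trivial elements in a torsion-free hyperbolic group are cyclic [BH, III.Γ.3]. Since $L$ surjects onto $F$, it follows that $L$ has no non-trivial cyclic normal subgroup.

**Lemma 3.2.** *$\operatorname{Out}(L)$ is finite.*

*Proof.* By the theorem of Paulin and Rips [Pa, BF], a hyperbolic group with infinite outer automorphism group splits non-trivially over a virtually cyclic subgroup. Suppose $L$ has such a splitting. It acts minimally on the Bass–Serre tree, with one orbit of edges.

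If every element of $Q$ is elliptic, then $Q$ fixes a vertex, because it is finitely generated. Its fixed subtree is $L$-invariant, so it is the whole tree. Then $Q$ lies in an edge group, which is torsion-free and virtually cyclic, hence cyclic. This contradicts Lemma 3.1.

Otherwise the axes of the hyperbolic elements of $Q$ form an $L$-invariant subtree, which is again the whole tree. Since $Q$ is finitely generated, it has finitely many orbits of edges on this subtree. So the image of an edge group has finite index in $L/Q=\Gamma$. This is impossible, because $\Gamma$ surjects onto $F$. ∎

Let $H\le L$ be the preimage of $\Delta$. It contains $Q$ and has infinite index. Let $B_{j,i}$ be the tuple consisting of

* fixed lifts of the elements of $T\subset\Delta$,
* lifts of the $k+j$ columns of $J_{j,i}$, and
* the elements $x,y$.

Since $Q\le\langle x,y\rangle$, every $B_{j,i}$ generates $H$.

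Define
$$G=\langle L,z\mid [z,h]=1\text{ for }h\in H\rangle\quad\text{if }n=2,\qquad G=L\quad\text{if }n\ge3.$$
The group $G$ is finitely presented, since $H$ is finitely generated. Let $\pi:G\to L$ be the retraction killing $z$ if $n=2$, and the identity if $n\ge3$.

For $n=2$, comparing presentations gives $G\cong\Phi\rtimes L$. Here $\Phi=\ker\pi$ is free on the conjugates $gzg^{-1}$, indexed by $gH\in L/H$. So $G$ is torsion-free and $\Phi$ has infinite rank.

We also write $\rho$ for the composite
$$G\xrightarrow{\pi}L\to\Gamma\to F\xrightarrow{\rho}U(E).$$

**Lemma 3.3.** *The representations $\rho\circ\varphi$, for $\varphi\in\operatorname{Aut}(G)$, lie in finitely many $U(E)$-conjugacy classes.*

*Proof.* By Lemma 3.2, it suffices to show that $\ker\pi$ is characteristic when $n=2$.

The subgroup $Q$ is normal in $G$, since it is normal in $L$ and commutes with $z$. Suppose $\pi\varphi(z)\ne1$. Then $\pi\varphi(Q)$ is normal in $L$ and lies in the cyclic centraliser of $\pi\varphi(z)$, so it is trivial. Thus $\varphi(Q)$ is a non-trivial finitely generated normal subgroup of $\Phi$. By Schreier's theorem such a subgroup of a free group has finite index. This would make $\Phi$ finitely generated, a contradiction.

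Hence $\varphi(z)\in\Phi$, and so $\varphi(\Phi)\subseteq\Phi$. The same applies to $\varphi^{-1}$. ∎

## 4. The complexes and their invariant

Chain complexes of universal covers are regarded as right modules. Let $Y$ be a finite connected $n$-complex with fundamental group $G$ and with $c$ cells of dimension $n$. For a representation $\sigma:G\to U(E)$ define
$$\Sigma(Y,\sigma)=\operatorname{im}\bigl(H_n(\widetilde Y)\otimes_{\mathbb ZG}E\to C_n(\widetilde Y)\otimes_{\mathbb ZG}E=E^c\bigr).$$
For $n=2$ this is the kernel of the Hopf map $H_2(Y;E)\to H_2(G;E)$. Conjugate representations give unitarily isomorphic modules, and
$$\Sigma(Y\vee S^n,\sigma)=\Sigma(Y,\sigma)\oplus E.\tag{4.1}$$

The number $\mu(\Sigma(Y,\sigma))$ is a homotopy invariant of the pair $(Y,\sigma)$. Indeed, a based cellular homotopy equivalence of $n$-complexes and its inverse induce mutually inverse maps on the $n$-cycles of the universal covers. They therefore give adjointable operators that restrict to mutually inverse maps between the modules $\Sigma$. These operators act fibrewise, so they preserve independence of tuples in $\Sigma$.

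Let $B$ be a finite tuple generating $H$. Let $O_B$ be a wedge of circles indexed by $B$, and map it to $K$ by edge loops representing the elements of $B$. Put
$$Y_B=K\cup_{O_B\times *}(O_B\times S^{n-1}).$$
Thus $Y_B$ is obtained from $K\vee S^{n-1}$ by attaching one $n$-cell $e_b$ for each $b\in B$.

For $n=2$ the attaching map of $e_b$ is the commutator $[z,b]$, where $z$ is the class of $S^1$. For $n\ge3$ it is the element $b-1$ of $\pi_{n-1}(K\vee S^{n-1})\cong\mathbb ZL$, with suitable lifts and orientations. In both cases $\pi_1(Y_B)=G$. Since $B$ generates $H$, we have:

**(4.2)** *For every $h\in H$, the attaching map associated with $h$ is null-homotopic in $Y_B$.*

Write $Y_{j,i}=Y_{B_{j,i}}$ and $Y=Y_{0,0}$.

**Proposition 4.3.** *$\Sigma(Y_{j,i},\rho)$ is unitarily isomorphic to $A^i$.*

*Proof.* Put $B=B_{j,i}$. Let $\mathfrak a$ be the augmentation ideal of $\mathbb ZH$. There is an exact sequence of right $\mathbb ZH$-modules
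$$0\to\mathcal R_B\to\mathbb ZH^B\xrightarrow{\partial_B}\mathfrak a\to0,\qquad\partial_B(e_b)=b-1.$$
Since $\mathbb ZG$ is free over $\mathbb ZH$, the kernel of the corresponding map $\mathbb ZG^B\to\mathbb ZG$ is $\mathcal R_B\,\mathbb ZG$.

*Step 1: $\Sigma(Y_B,\rho)$ is the image of $\mathcal R_B\otimes_{\mathbb ZH}E$ in $E^B$.*

For $n\ge3$ this holds because $H_n(\widetilde Y_B)=\mathcal R_B\,\mathbb ZG$.

Let $n=2$. With suitable lifts and orientations,
$$\partial e_b=e_z(b-1)-\gamma_b(z-1).$$
Here $e_z$ is the 1-cell of $S^1$, and $\gamma_b\in C_1(\widetilde K)$ is a path with boundary $b-1\in C_0(\widetilde K)=\mathbb ZL$.

Consider a 2-cycle $u+w$, where $u\in C_2(\widetilde K)\otimes_{\mathbb ZL}\mathbb ZG$ and $w\in\mathbb ZG^B$. The coefficient of $e_z$ in its boundary shows that $w\in\mathcal R_B\,\mathbb ZG$. Applying $\pi$ to the coefficients kills $z-1$, so $\pi(u)$ is a 2-cycle of $\widetilde K$. Since $K$ is aspherical, $\pi(u)=0$. As $\rho$ factors through $\pi$, the chain $u$ contributes zero after tensoring with $E$. This proves one inclusion.

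Conversely, let $w=\sum e_bw_b\in\mathcal R_B$. Then $\gamma=\sum\gamma_bw_b$ is a 1-cycle of $\widetilde K$, so $\gamma=\partial u$ for some $u\in C_2(\widetilde K)$. Since $z$ commutes with each $w_b\in\mathbb ZH$, we have $\partial w=-\gamma(z-1)$. So $w+u(z-1)$ is a cycle, and it agrees with $w$ after tensoring with $E$. This proves the other inclusion.

*Step 2: computing the image.*

By Step 1 and right exactness of the tensor product,
$$\Sigma(Y_B,\rho)=\ker\bigl(\partial_B\otimes1:E^B\to\mathfrak a\otimes_{\mathbb ZH}E\bigr),$$
and $\partial_B\otimes1$ is onto.

Let $\delta_0:F\to R^T$ be the Fox derivation. It sends $t\in T$ to the $t$-th basis vector and satisfies $\delta_0(ff')=\delta_0(f)f'+\delta_0(f')$. For $h\in H$ with image $(v,f)\in\Delta$, put
$$\delta(h)=(\delta_0(f),v)\in R^T\oplus R^k\oplus R^2.$$
Then $\delta(hh')=\delta(h)h'+\delta(h')$, where $H$ acts through $F$. Hence $h-1\mapsto\delta(h)$ is a homomorphism of right $\mathbb ZH$-modules. It induces a map
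$$\theta:\mathfrak a\otimes_{\mathbb ZH}E\to E^T\oplus E^k\oplus E^2.$$
By the definition of $B_{j,i}$,
$$\theta\circ(\partial_{B_{j,i}}\otimes1)=1\oplus\rho(J_{j,i})\oplus1.$$
For $(j,i)=(0,0)$ this composite is the identity. Since $\partial_{B_{0,0}}\otimes1$ is onto, $\theta$ is injective. Therefore $\Sigma(Y_{j,i},\rho)=\ker\rho(J_{j,i})$ for all $(j,i)$, and (2.2) completes the proof. ∎

## 5. Doubles

A finite connected complex of dimension at most $n$ has a stably framed $(2n+1)$-dimensional handle thickening $N$, with one handle for each cell [Wa, KS]. To construct it, represent each attaching map in turn by an embedded sphere in the boundary, using general position. Then frame the sphere so that the stable framing extends over the handle.

We call $\partial N$ a *double* of the complex. It is closed, smooth and stably parallelisable. The pair $(N,\partial N)$ is $n$-connected, since the dual handles have index at least $n+1$. In particular $\pi_1(\partial N)=\pi_1(N)$.

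Fix a thickening $N'$ of the common subcomplex of the $Y_{j,i}$, namely $K\vee S^{n-1}$ together with the $n$-cells belonging to $T,x,y$. Attach $k+j$ further $n$-handles to obtain a thickening $N_{j,i}$ of $Y_{j,i}$. For $(j,i)\ne(0,0)$, choose their attaching regions disjoint from those used for $N_{0,0}$. Put
$$M_{j,i}=\partial N_{j,i},\qquad M=M_{0,0}.$$

**Lemma 5.1.** *$M_{j,i}\#kW$ is diffeomorphic to $M\#(j+k)W$, and $Y_{j,i}\vee kS^n\simeq Y\vee(j+k)S^n$.*

*Proof.* We may assume $(j,i)\ne(0,0)$. Attach both sets of handles to $N'$, obtaining a stably framed manifold $N^+$.

This manifold is $N_{j,i}$ with $k$ additional $n$-handles. By (4.2) their attaching spheres are null-homotopic in $N_{j,i}$, hence in $\partial N_{j,i}$. Homotopic embeddings of a closed $(n-1)$-manifold in a $2n$-manifold are isotopic by general position. So the attaching spheres form a trivial link.

Each handle therefore contributes a boundary connected summand that is a $D^{n+1}$-bundle over $S^n$. This bundle is stably trivial because $N^+$ is stably parallelisable. It is then trivial because its rank exceeds $n$. Thus $\partial N^+\cong M_{j,i}\#kW$ and $N^+\simeq Y_{j,i}\vee kS^n$.

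Viewing $N^+$ instead as $N_{0,0}$ with $k+j$ additional handles gives $\partial N^+\cong M\#(j+k)W$ and $N^+\simeq Y\vee(j+k)S^n$. ∎

We now define the invariant for manifolds. Let $X$ be a closed oriented topological $2n$-manifold with fundamental group $G$. Its equivariant intersection form on $H_n(\widetilde X)$ is
$$\lambda(u,v)=\sum_{g\in G}(ug\cdot v)\,g.$$
For the involution $\bar g=g^{-1}$, it satisfies $\lambda(ua,vb)=\bar a\lambda(u,v)b$ and $\overline{\lambda(u,v)}=(-1)^n\lambda(v,u)$.

Given $\sigma:G\to U(E)$, we obtain an $A$-valued hermitian form on $H_n(\widetilde X)\otimes_{\mathbb ZG}E$ by
$$h(u\otimes e,\,v\otimes f)=\kappa\,\langle e,\sigma(\lambda(u,v))f\rangle.$$
Let $\nu(X,\sigma)$ be the supremum of those $d$ for which there are $d$ elements whose Gram matrix for $h$ is positive definite at every point of $\Omega$. This number depends only on $\lambda$ and $\sigma$. It is therefore an oriented homotopy invariant of the pair $(X,\sigma)$.

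**Proposition 5.2 (doubling formula).** *Let $X=\partial N$ be a double of a finite $n$-complex $Y'$ with fundamental group $G$, and give $X$ either orientation. Let $V$ be a closed oriented simply connected topological $2n$-manifold. For every $\sigma:G\to U(E)$,*
$$\nu(X\#V,\sigma)=\mu\bigl(\Sigma(Y',\sigma)\oplus E^{b^+(V)}\bigr).$$

*Proof.* Write $\Sigma=\Sigma(Y',\sigma)\subseteq E^c$, $\ \mathcal H=H_n(\widetilde X)\otimes_{\mathbb ZG}E$ and $b^\pm=b^\pm(V)$.

The equivariant intersection form of $X\#V$ is the orthogonal sum of that of $X$ and the form of $V$ extended to $\mathbb ZG$. Diagonalising the latter over $\mathbb C$, we identify the hermitian module of $X\#V$ with
$$(\mathcal H,h)\ \perp\ (E^{b^+},\langle\ ,\ \rangle)\ \perp\ (E^{b^-},-\langle\ ,\ \rangle).$$

The inclusion $X\subset N\simeq Y'$ induces an $A$-linear map $P:\mathcal H\to E^c$. It has three properties.

*(i) The image of $P$ is $\Sigma$.* This holds because $(N,X)$ is $n$-connected, so that $H_n(\widetilde X)\to H_n(\widetilde N)$ is onto.

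*(ii) If $P\alpha$ vanishes at $\omega$, then $h(\alpha,\alpha)(\omega)=0$.* Consider homology with coefficients in the unitary local system $E_\omega$. The number $h(\alpha,\alpha)(\omega)$ is $\kappa$ times the twisted self-intersection number of the image $\alpha_\omega\in H_n(X;E_\omega)$. Since $H_n(N;E_\omega)\subseteq E_\omega^c$, the hypothesis says that $\alpha_\omega$ maps to zero in $H_n(N;E_\omega)$. By Poincaré–Lefschetz duality with local coefficients, the class dual to $\alpha_\omega$ extends over $N$. Its cup square, formed using the inner product of $E_\omega$, therefore evaluates to zero on $[X]=\partial[N]$.

*(iii) There is a map $\beta:E^c\to\mathcal H$ with $P\beta=0$ and $h(\beta(e),\alpha)=\langle e,P\alpha\rangle$.* Let $\beta_1,\dots,\beta_c\in H_n(\widetilde X)$ be lifts of the belt spheres of the $n$-handles. They bound the cocores, so they map to zero in $H_n(\widetilde N)$. The coefficient of a handle in a cycle is the intersection number of the cycle with the cocore. So, with suitable lifts and orientations, $\lambda(\beta_l,u)$ is the $l$-th coordinate of the image of $u$ in $C_n(\widetilde{Y'})=\mathbb ZG^c$. Now put $\beta(e)=\sum_l\beta_l\otimes\kappa e_l$, and use $\kappa\bar\kappa=1$.

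*Upper bound.* Consider the map
$$(\alpha,e^+,e^-)\mapsto(P\alpha,e^+)\in\Sigma\oplus E^{b^+}.$$
By (ii), an element whose image vanishes at $\omega$ has self-pairing at most $0$ at $\omega$. Apply this to the complex linear combinations of a tuple whose Gram matrix is positive definite everywhere. It shows that the image of the tuple is independent. Hence $\nu\le\mu$.

*Lower bound.* Let $(f_a,e_a)$, $1\le a\le d$, be independent elements of $\Sigma\oplus E^{b^+}$. By (i), choose $\alpha_a\in\mathcal H$ with $P\alpha_a=f_a$. For $t>0$ put
$$\eta_a=\bigl(\alpha_a+t\beta(f_a),\ \sqrt{2t}\,e_a,\ 0\bigr).$$
By (iii), the Gram matrix of the $\eta_a$ has entries
$$h(\alpha_a,\alpha_{a'})+2t\bigl(\langle f_a,f_{a'}\rangle+\langle e_a,e_{a'}\rangle\bigr).$$
The matrix in parentheses is positive definite at every point of the compact space $\Omega$. So for large $t$ the whole matrix is positive definite everywhere. Hence $\nu\ge\mu$. ∎

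Combining Proposition 5.2, Proposition 4.3 and Lemma 2.1(b), we obtain
$$\nu(M_{j,i}\#V,\rho)=i\qquad\text{whenever }b^+(V)<k.\tag{5.3}$$

## 6. Proofs of the theorems

We first choose the sets $I_j$. For $i,j\ge0$, let $\mathcal N_{j,i}$ be the set of finite values among
$$\mu\bigl(\Sigma(Y_{j,i},\rho\circ\varphi)\oplus E^r\bigr),\qquad\varphi\in\operatorname{Aut}(G),\quad0\le r<k.$$
This set is finite by Lemma 3.3. So we can inductively choose an infinite set $I_j$ of non-negative integers such that
$$i'\notin\mathcal N_{j,i}\qquad\text{for all }i<i'\text{ in }I_j.\tag{6.1}$$

**Proof of Theorem A.** Part (1) is Lemma 5.1.

*Part (3).* Suppose $M_{j,i}\#rW\simeq X\#(r+1)W$ with $r<k$. Then the equivariant intersection form of $M_{j,i}\#rW$ has $r+1$ hyperbolic planes as an orthogonal summand. This holds for either degree of the equivalence, since a hyperbolic plane is isometric to its negative.

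It follows that the form of $M_{j,i}\#(k-1)W$ has $k$ hyperbolic planes as an orthogonal summand. The associated hermitian module then contains $(E^k,\langle\ ,\ \rangle)$. By Lemma 2.1(a),
$$\nu(M_{j,i}\#(k-1)W,\rho)=\infty.$$
This contradicts (5.3).

*Part (4).* Reversing all orientations if necessary, assume that $r=b^+(V)<k$. Suppose that
$$f:M_{j,i}\#V\to M_{j,i'}\#V$$
is a homotopy equivalence, where $i<i'$ lie in $I_j$. Let $\varphi\in\operatorname{Aut}(G)$ be the automorphism it induces, and let $\epsilon=\pm1$ be its degree.

We claim that $b^+(\epsilon V)=r$. Only $\epsilon=-1$ needs an argument. If $n$ is odd, then $b^+(V)=b^-(V)$ automatically. If $n$ is even, doubles have signature zero because they bound. An equivalence of degree $-1$ then forces $V$ to have signature zero. This proves the claim.

By (5.3), homotopy invariance and Proposition 5.2,
$$i'=\nu(M_{j,i'}\#V,\rho)=\nu(\epsilon M_{j,i}\#\epsilon V,\rho\circ\varphi)=\mu\bigl(\Sigma(Y_{j,i},\rho\circ\varphi)\oplus E^r\bigr).$$
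Thus $i'\in\mathcal N_{j,i}$, contradicting (6.1).

*Part (2).* Suppose $M_{j,i}\#rW\simeq M_{j',i'}\#r'W$ with $r,r'<k$. Part (3), applied in both directions, gives $r=r'$. By (1),
$$\chi(M_{j,i})=\chi(M)+2(-1)^nj,$$
so $j=j'$. Part (4) with $V=rW$, where $0W=S^{2n}$, gives $i=i'$. ∎

**Proof of Theorem B.** The stable equivalence is part of Lemma 5.1.

Suppose $Y_{j,i}\vee rS^2\simeq Y_{j',i'}\vee r'S^2$ with $r\le r'<k$. If $r<r'$, add $k-1-r$ spheres to both sides. By (4.1), Proposition 4.3 and Lemma 2.1, the left side then has $\mu(\Sigma)=i$ for the representation $\rho$. The right side has at least $k$ sphere summands, so it has $\mu(\Sigma)=\infty$ for every representation on $E$. This contradiction gives $r=r'$. Euler characteristics then give $j=j'$.

If $i\ne i'$, we may assume $i<i'$. Homotopy invariance gives
$$i'=\mu\bigl(\Sigma(Y_{j,i},\rho\circ\varphi)\oplus E^r\bigr)$$
for some $\varphi\in\operatorname{Aut}(G)$. This contradicts (6.1). ∎
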